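# Purely Exponential Volume Growth of Harmonic Manifolds and the Lichnerowicz Conjecture for Closed Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the volume growth of noncompact simply connected harmonic manifolds. Such a manifold, of dimension $m+1$, has a volume density $f(r)$ that depends only on the radius, and $f'/f$ tends to a constant $h$. We prove that, unless the manifold is flat,
$$
\Big(\frac mh\sinh\frac{hr}{m}\Big)^m\le f(r)\le c\,e^{hr}\qquad(r>0)
$$
for some constant $c$. The volume growth is therefore always purely exponential. Combined with theorems of Szabó and Knieper, this proves the Lichnerowicz conjecture for all closed manifolds: a closed harmonic manifold is flat or locally symmetric of rank one. The lower bound comes from applying the proof of the cyclic sine-product inequality of Li, Jian, Wang and Wei to Jacobi tensors. The upper bound is obtained by carrying a three-point identity for these tensors one order further.

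## I. Introduction

A Riemannian manifold is *harmonic* if its volume density in normal coordinates about each point is a radial function. Equivalently, harmonic functions on it have the mean value property. Flat spaces and rank-one symmetric spaces are harmonic. The Lichnerowicz conjecture, which goes back to 1944 [12], asserts that locally there are no other examples.

Szabó [17] proved the conjecture when the universal cover is compact. Damek and Ricci [6] then found noncompact counterexamples, but none of these has a compact quotient. The conjecture thus remained open for closed manifolds with infinite fundamental group.

Let $X$ be a complete, simply connected, noncompact harmonic manifold with volume density $f$, and let $h=\lim_{r\to\infty}f'(r)/f(r)$. Ranjan and Shah [16] showed that $X$ is flat if $h=0$. When $h>0$, one says that $X$ has *purely exponential volume growth* if $f(r)e^{-hr}$ stays between two positive constants for $r\ge1$.

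Knieper [10] showed that this property is equivalent to Gromov hyperbolicity of $X$. He verified it when $X$ has no focal points, and he proved the Lichnerowicz conjecture for closed manifolds with Gromov hyperbolic fundamental group. For general $X$, Nikolayevsky [13] had shown that $f$ is an exponential polynomial. This leaves open the possibility that $f$ grows like $r^ke^{hr}$ with $k\ge1$.

In this paper we exclude that possibility. We prove that every nonflat $X$ satisfies
$$
f(r)=c\,e^{hr}\big(1+O(e^{-\varepsilon r})\big)\qquad(r\to\infty)
$$
for some $c,\varepsilon>0$. It follows that every closed harmonic manifold is flat or locally symmetric of rank one. As far as we know, both statements were previously available only under additional hypotheses; see Table I.

For the lower bound we adapt an argument of Li, Jian, Wang and Wei [11] from the theory of analog codes. They take a three-term identity for sines and pass to geometric means. Superadditivity of the geometric mean gives a quadratic inequality, which they compare with the exact identity at a point where a ratio is smallest. On a harmonic manifold, Jacobi tensors play the role of the sines, and the geometric mean of their singular values is $F=f^{1/m}$, where $m=\dim X-1$. The same steps give
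$$
F(a+b)F(b+c)\ge F(a)F(c)+F(b)F(a+b+c),
$$
and from this the concavity of $\log f$ and the lower bound for $f$.

The new step concerns the three-point identity behind this inequality. We realize it as the leading term of an asymptotic expansion and compute the next term. That term shows that a primitive of $(f'/f)^2$ is a quotient of exponential polynomials. By concavity, a factor $r^k$ in $f$ would put the term $2hk\log r$ into this primitive, which is impossible.

Several ingredients come from earlier work. Deducing that a function is an exponential polynomial from a separation of variables along a geodesic is Nikolayevsky's idea [13]. Determinant inequalities for Jacobi tensors go back to Berger and Kazdan [3, Appendices D and E], and identities like our Lemma 3 are used in [10]. The absence of logarithms is reminiscent of the trivial-monodromy conditions of Duistermaat and Grünbaum [7]. Zimmer [20] has related results on closed asymptotically harmonic manifolds. The recent preprint [15] on the Blaschke conjecture bears on harmonic manifolds with compact universal cover, the case already covered by [17].

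**Table I. Results on complete harmonic manifolds**

| Hypothesis | Conclusion | Reference |
|---|---|---|
| Dimension at most 5 | Flat or locally rank-one symmetric | [12], [18], [13] |
| Compact universal cover | Locally rank-one symmetric | [17] |
| Closed, negative curvature | Locally rank-one symmetric | [8], [2], [4] |
| Closed, no focal points or hyperbolic $\pi_1$ | Flat or locally rank-one symmetric | [10] |
| **Closed** | **Flat or locally rank-one symmetric** | **Theorem 11** (with Theorem 16) |
| $X$ homogeneous | Flat, rank-one symmetric or Damek–Ricci | [9] |
| $X$ nonflat, no focal points | Purely exponential growth | [10] |
| **$X$ nonflat** | **Purely exponential growth** | **Theorem 11** |

Section II fixes notation and states the two problems. Section III proves the product inequality and the lower bound. Section IV proves the upper bound, assuming an addition theorem that is established in Section V. Section VI treats closed manifolds and further consequences.

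## II. Preliminaries

Throughout, $X$ is a complete, simply connected, noncompact harmonic manifold of dimension $m+1\ge2$. We use the following standard facts [1], [3, Chapter 6].

The manifold $X$ has no conjugate points, and every exponential map is a diffeomorphism. In polar coordinates about any point, the volume element is $f(r)\,dr\,dv$. Here $f$ is smooth and positive on $(0,\infty)$, does not depend on the point, and satisfies $f(r)=r^m(1+O(r^2))$ as $r\to0$. The sphere $S(x,r)$ has area $\omega f(r)$, where $\omega$ is the area of the unit $m$-sphere. Away from $z$,
$$
\Delta\big(\psi\circ d(\cdot,z)\big)=\Big(\psi''+\frac{f'}{f}\psi'\Big)\circ d(\cdot,z). \tag{1}
$$
The limit $h=\lim_{r\to\infty}f'/f$ exists and is nonnegative; this is also proved in Theorem 8.

**Theorem 1** ([16], [17]).

1. If $h=0$, then $X$ is flat.
2. A compact simply connected harmonic manifold is a rank-one symmetric space.

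**Theorem 2** ([10]).

1. For nonflat $X$, the following are equivalent: $X$ has purely exponential volume growth; $X$ is Gromov hyperbolic; the geodesic flow of $X$ is Anosov with respect to the Sasaki metric.
2. A closed harmonic manifold with Gromov hyperbolic fundamental group is flat or locally symmetric of rank one.

The second part of Theorem 2 builds on the rigidity theorems of [2], [4] and [8]. These results leave two questions.

**Problem A** (cf. [10]). Does every nonflat $X$ have purely exponential volume growth?

**Problem B** (Lichnerowicz conjecture for closed manifolds). Is every closed harmonic manifold flat or locally symmetric of rank one?

We answer both affirmatively.

### A. A three-point identity for Jacobi tensors

Fix a unit-speed geodesic $\gamma$ and a parallel orthonormal frame of its normal bundle. Let $R(t)$ be the matrix of the Jacobi operator, and let $A(s,t)$ be the $m\times m$ matrix defined by
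$$
\partial_t^2A+R(t)A=0,\qquad A(s,s)=0,\qquad \partial_tA(s,s)=I .
$$
Harmonicity gives $|\det A(s,t)|=f(|t-s|)$ for $s\ne t$. Put
$$
W(s,t)=\partial_tA(s,t)\,A(s,t)^{-1}.
$$
This matrix is symmetric. The Hessian of $d(\gamma(s),\cdot)$ at $\gamma(t)$, restricted to the normal space, is $W(s,t)$ if $s<t$ and $-W(s,t)$ if $s>t$.

**Lemma 3.** For distinct $s,u,t$,
$$
\big|\det\big(W(u,t)-W(s,t)\big)\big|=\frac{f(|u-s|)}{f(|t-s|)\,f(|t-u|)} . \tag{2}
$$
If $s<u<t$, then $W(u,t)-W(s,t)$ is positive definite.

*Proof.* The Wronskian
$$
A(s,t)^{T}\partial_tA(u,t)-\partial_tA(s,t)^{T}A(u,t)=A(s,t)^{T}\big(W(u,t)-W(s,t)\big)A(u,t)
$$
does not depend on $t$. At $t=u$ its left side equals $A(s,u)^T$. Taking determinants gives (2).

In particular, $W(u,t)-W(s,t)$ is nonsingular for all $u\in(s,t)$. As $u\uparrow t$ we have $(t-u)W(u,t)\to I$, so the difference is positive definite for $u$ near $t$. By continuity it is positive definite on all of $(s,t)$. ∎

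For the scalar kernel $A(s,t)=\sin(t-s)$, formula (2) is the addition formula for cotangents.

### B. Exponential polynomials

An *exponential polynomial* is a finite sum $E(r)=\sum_jp_j(r)e^{\zeta_jr}$ with distinct $\zeta_j\in\mathbb C$ and nonzero polynomials $p_j$. If $E\neq0$, its *type* is the pair $(\sigma,k)$, where $\sigma=\max_j\operatorname{Re}\zeta_j$ and $k$ is the largest degree of a $p_j$ with $\operatorname{Re}\zeta_j=\sigma$.

**Lemma 4.** If $E$ has type $(\sigma,k)$, then
$$
0<\limsup_{r\to\infty}\frac{|E(r)|}{r^ke^{\sigma r}}<\infty .
$$
If $E$ has type $(0,0)$ and tends to $c$ as $r\to\infty$, then $E(r)=c+O(e^{-\varepsilon r})$ for some $\varepsilon>0$.

*Proof.* We have $E(r)=r^ke^{\sigma r}(T(r)+o(1))$, where $T(r)=\sum c_je^{i\beta_jr}$ is a nonzero finite sum with distinct real $\beta_j$. The function $T$ is bounded, and the mean value of $|T|^2$ on $(0,\infty)$ is $\sum|c_j|^2>0$. This proves the first claim.

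For type $(0,0)$, the error $E-T$ is exponentially small. If $E\to c$, then $|T-c|^2$ has mean value zero, so $T\equiv c$. ∎

Call a function of $(a,b)\in(0,\infty)^2$ *separable* if it is a finite sum $\sum_i\alpha_i(a)\beta_i(b)$. Sums and products of separable functions are separable. The next lemma is the classical solution of the Levi-Civita functional equation.

**Lemma 5.** Let $E$ be smooth on $(0,\infty)$. If $E(a+b)$ is separable, then $E$ is an exponential polynomial.

*Proof.* The functions $b\mapsto E(a+b)$ lie in one finite-dimensional space, which is closed under pointwise limits. Differentiating in $a$, we see that this space contains $b\mapsto E^{(j)}(a+b)$ for every $j$. Hence, on each interval $(a,\infty)$, the function $E$ satisfies a nontrivial linear differential equation with constant coefficients, and so agrees with an exponential polynomial. By analyticity, this exponential polynomial does not depend on $a$. ∎

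## III. Sharp lower bound for the density

In this section we follow the proof of the cyclic sine-product inequality in [11]. We need superadditivity of the geometric mean in its matrix form, which is Minkowski's determinant inequality.

**Lemma 6.** For positive definite $m\times m$ matrices $P$ and $P'$,
$$
\det(P+P')^{1/m}\ge\det(P)^{1/m}+\det(P')^{1/m}.
$$

*Proof.* After a simultaneous congruence, $P$ and $P'$ are diagonal, with entries $p_i$ and $p_i'$. By the AM–GM inequality,
$$
\prod_i\Big(\frac{p_i}{p_i+p_i'}\Big)^{1/m}+\prod_i\Big(\frac{p_i'}{p_i+p_i'}\Big)^{1/m}\le\frac1m\sum_i\frac{p_i+p_i'}{p_i+p_i'}=1 . \qquad ∎
$$

**Theorem 7** (Density-Product Inequality). Let $F=f^{1/m}$. For all $a,b,c>0$,
$$
F(a+b)F(b+c)\ge F(a)F(c)+F(b)F(a+b+c). \tag{3}
$$

*Proof.* Let $t=a+b+c$, and write $W_0=W(0,t)$, $W_1=W(a,t)$ and $W_2=W(a+b,t)$. Apply Lemma 6 to
$$
W_2-W_0=(W_1-W_0)+(W_2-W_1).
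$$
By Lemma 3, both summands are positive definite, and the inequality reads
$$
\frac{F(a+b)}{F(t)F(c)}\ge\frac{F(a)}{F(t)F(b+c)}+\frac{F(b)}{F(b+c)F(c)} .
$$
Multiplying by $F(t)F(b+c)F(c)$ gives (3). ∎

**Theorem 8.** The function $f$ is increasing, and $f'/f$ decreases to a limit $h\ge0$. If $h>0$, then
$$
f(r)\ge\Big(\frac mh\sinh\frac{hr}m\Big)^m\qquad(r>0). \tag{4}
$$

*Proof.* Taking $a=c=r$ in (3) gives $F(r+b)\ge F(r)$, so $f$ is increasing. Taking $a=c=\delta$ and $b=r-\delta$ gives
$$
F(r)^2\ge F(\delta)^2+F(r-\delta)F(r+\delta).
$$
Divide by $\delta^2$ and let $\delta\to0$. Since $F(\delta)/\delta\to1$, we obtain $F'^2-FF''\ge1$, that is,
$$
(\log F)''\le-F^{-2}. \tag{5}
$$
Thus $f'/f$ is nonnegative and decreasing, and $h$ exists.

Suppose $h>0$. Fix $0<\kappa<h/m$ and put $S(r)=\sinh(\kappa r)/\kappa$, so that $(\log S)''=-S^{-2}$. The ratio $F/S$ tends to $1$ as $r\to0$. It tends to $\infty$ as $r\to\infty$, because $(\log F)'\ge h/m$.

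If $F/S<1$ somewhere, then the ratio attains a minimum less than $1$ at some $r>0$. At that point,
$$
(\log F)''\ge(\log S)''=-S^{-2}>-F^{-2},
$$
which contradicts (5). Hence $F\ge S$. Letting $\kappa\uparrow h/m$ gives (4). ∎

*Remark 1.* Real hyperbolic spaces give equality in (3) and (4). The monotonicity of $f'/f$ is well known, and the limiting form of (4) as $r\to\infty$ appears in [10].

## IV. Upper bound for the density

Define
$$
V=\frac{(\sqrt f)''}{\sqrt f}=\frac12\Big(\frac{f'}f\Big)'+\frac14\Big(\frac{f'}f\Big)^2,\qquad Q(r)=\int_1^rV(\rho)\,d\rho . \tag{6}
$$
The upper bound rests on the following theorem, whose proof occupies Section V. Its assertion about $f$ is due to Nikolayevsky [13]. The assertion about $Q$ is new.

**Theorem 9** (Second-Order Addition Theorem). The functions $f(a+b)$ and $f(a+b)^3Q(a+b)$ are separable. Consequently, $f$ and $f^3Q$ are exponential polynomials.

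Put $G(r)=f(r)e^{-hr}$. The next lemma relates $Q$ to the size of $G$.

**Lemma 10.** The function $G$ is nondecreasing and is an exponential polynomial of type $(0,k)$ for some $k\ge0$. Moreover,
$$
Q(r)-\frac{h^2r}{4}=\frac h2\log G(r)+O(1)\qquad(r\to\infty). \tag{7}
$$

*Proof.* Let $\theta=(\log G)'=f'/f-h$. By Theorem 8, $\theta$ decreases to $0$. Hence $G$ is nondecreasing and $\log G(r)=o(r)$. By Theorem 9 and Lemma 4, $G$ is an exponential polynomial of type $(0,k)$ for some $k$, and $G(r)=O(r^k)$.

Since $\theta$ is decreasing,
$$
0\le(r-1)\theta(r)\le\int_1^r\theta=\log G(r)-\log G(1)=O(\log r).
$$
Therefore $\theta^2$ is integrable on $[1,\infty)$. By (6),
$$
V=\frac{h^2}4+\frac h2\theta+\frac12\theta'+\frac14\theta^2 .
$$
The last two terms have bounded integrals over $[1,r]$, and (7) follows. ∎

**Theorem 11.** If $X$ is not flat, then there are $c,\varepsilon>0$ such that $f(r)\le c\,e^{hr}$ for all $r>0$ and
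$$
f(r)=c\,e^{hr}\big(1+O(e^{-\varepsilon r})\big)\qquad(r\to\infty).
$$
In particular, $X$ has purely exponential volume growth.

*Proof.* By Theorem 1, $h>0$. Let $(0,k)$ be the type of $G$, and suppose that $k\ge1$. By Theorem 9,
$$
N(r)=G(r)^3\Big(Q(r)-\frac{h^2r}4\Big)=e^{-3hr}\Big(f(r)^3Q(r)-\frac{h^2r}4f(r)^3\Big)
$$
is an exponential polynomial.

By Lemma 4, there are $\delta>0$ and $r_j\to\infty$ with $G(r_j)\ge\delta r_j^k$. Since $h>0$ and $k\ge1$, formula (7) gives
$$
\frac{N(r_j)}{r_j^{3k}}\longrightarrow\infty. \tag{8}
$$
In particular, $N\ne0$.

On the other hand, (7) and $G(r)=O(r^k)$ give $N(r)=O(r^{3k}\log r)$. By Lemma 4, the type $(\sigma,l)$ of $N$ then has either $\sigma<0$, or $\sigma=0$ and $l\le3k$. In both cases $N(r)=O(r^{3k})$, which contradicts (8).

Hence $k=0$. The positive nondecreasing function $G$ is then bounded, so it increases to a limit $c>0$. The error term comes from Lemma 4. ∎

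This solves Problem A.

## V. Proof of the second-order addition theorem

We integrate a radial eigenfunction of $\Delta$ over a sphere in two ways, once by the mean value property and once by Laplace's method. Three auxiliary lemmas are needed.

**Lemma 12.** For each $\lambda>0$ there is a positive nondecreasing solution $\varphi_\lambda$ of
$$
\varphi''+\frac{f'}f\varphi'=\lambda^2\varphi \tag{9}
$$
on $(0,\infty)$ with the following property. If $\Delta u=\lambda^2u$ near the closed ball of radius $a$ about $x$, then
$$
\int_{S(x,a)}u=\omega f(a)\,\varphi_\lambda(a)\,u(x). \tag{10}
$$

*Proof.* Let $M(r)$ be the mean of $u$ over $S(x,r)$. The divergence theorem gives $f(r)M'(r)=\lambda^2\int_0^rfM$, so
$$
M(r)=M(0)+\lambda^2\int_0^r\frac1{f(\rho)}\int_0^\rho f(s)M(s)\,ds\,d\rho .
$$
Since $f$ is increasing, $f(s)/f(\rho)\le1$ in this integral. Picard iteration therefore gives a unique continuous solution for each value of $M(0)$. Let $\varphi_\lambda$ be the solution on $[0,\infty)$ with initial value $1$. It is positive and nondecreasing, it satisfies (9), and $M=u(x)\varphi_\lambda$ on $[0,a]$. ∎

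**Lemma 13.** Let $I=[r_0,r_1]\subset(0,\infty)$. For large $\lambda$ there are a solution $\psi_\lambda$ of (9) on $(0,\infty)$ and a number $c_\lambda>0$ such that, as $\lambda\to\infty$,
$$
\psi_\lambda(r)=f(r)^{-1/2}e^{-\lambda r}\Big(1-\frac{Q(r)}{2\lambda}+O(\lambda^{-2})\Big) \tag{11}
$$
uniformly on $I$, and
$$
\varphi_\lambda(a)=c_\lambda f(a)^{-1/2}e^{\lambda a}\Big(1+\frac{Q(a)}{2\lambda}+O(\lambda^{-2})\Big) \tag{12}
$$
for each fixed $a\in(r_0,r_1]$.

*Proof.* The substitution $w=\sqrt f\,\varphi$ turns (9) into $w''=(\lambda^2+V)w$. By the Liouville–Green expansion [14, Chapter 10], this equation has solutions $w_\pm$ with
$$
w_\pm(r)=e^{\pm\lambda r}\Big(1\pm\frac{Q(r)}{2\lambda}+O(\lambda^{-2})\Big),\qquad w_\pm'(r)=\pm\lambda e^{\pm\lambda r}\big(1+O(\lambda^{-1})\big),
$$
uniformly on $I$. They extend to $(0,\infty)$ because the equation is linear. Take $\psi_\lambda=w_-/\sqrt f$.

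Write $w=\sqrt f\,\varphi_\lambda=c_+w_++c_-w_-$. For large $\lambda$ the Wronskian $D=w_+'w_--w_+w_-'$ is positive, and
$$
c_+D=w'w_--ww_-',\qquad c_-D=ww_+'-w'w_+ .
$$
We have $w>0$ and $w'\ge0$. Evaluating at $r_0$ gives, for large $\lambda$,
$$
c_+D\ge\tfrac12(w'+\lambda w)(r_0)\,e^{-\lambda r_0},\qquad |c_-|D\le2(w'+\lambda w)(r_0)\,e^{\lambda r_0}.
$$
Thus $c_+>0$ and $|c_-|\le4c_+e^{2\lambda r_0}$. At $a>r_0$, the term $c_-w_-$ is therefore $O(e^{-2\lambda(a-r_0)})$ times $c_+e^{\lambda a}$. This proves (12) with $c_\lambda=c_+$. ∎

The third lemma is Laplace's method with its first correction term; see [19, Chapter IX].

**Lemma 14.** Let $\Phi$ and $B$ be smooth on a closed ball about $0\in\mathbb R^m$. Suppose that $\Phi$ attains its minimum only at $0$, with positive definite Hessian $H$ there. Then, as $\lambda\to\infty$,
$$
\int e^{-\lambda\Phi}B\,d\eta=\Big(\frac{2\pi}\lambda\Big)^{m/2}\frac{e^{-\lambda\Phi(0)}}{\sqrt{\det H}}\Big(B(0)+\frac L\lambda+O(\lambda^{-2})\Big),
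$$
where
$$
\begin{aligned}
L={}&\tfrac12B_{ij}H^{ij}-\tfrac12B_i\Phi_{jkl}H^{ij}H^{kl}-\tfrac18B\,\Phi_{ijkl}H^{ij}H^{kl}\\
&+B\,\Phi_{ijk}\Phi_{lpq}\Big(\tfrac18H^{ij}H^{kl}H^{pq}+\tfrac1{12}H^{il}H^{jp}H^{kq}\Big).
\end{aligned}
$$
Here subscripts denote partial derivatives, everything is evaluated at $0$, $(H^{ij})=H^{-1}$, and repeated indices are summed.

We will use only that $L$ is a polynomial in these quantities, of degree at most three in the entries of $H^{-1}$.

*Proof of Theorem 9.* Fix a geodesic $\gamma$ and put $o=\gamma(0)$. Fix normal coordinates $(\eta,\tau)\in\mathbb R^m\times\mathbb R$ at $o$, adapted to the frame of Section II, in which $\gamma(\tau)=(0,\tau)$. For $a,b>0$, let
$$
\Sigma_a=S(\gamma(-a),a),\qquad q_b=d(\cdot,\gamma(b)).
$$
The sphere $\Sigma_a$ passes through $o$ and depends only on $a$. The function $q_b$ depends only on $b$. By the triangle inequality, $b\le q_b\le2a+b$ on $\Sigma_a$. Since geodesics between two points are unique, the value $b$ is attained only at $o$.

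*Step 1: the phase and the amplitude.* Near $o$, the sphere $\Sigma_a$ is a graph $\tau=s_a(\eta)$ with area element $J_a(\eta)\,d\eta$, where $J_a(0)=1$. Put
$$
\Phi(\eta)=q_b(\eta,s_a(\eta)),\qquad B(\eta)=f(\Phi(\eta))^{-1/2}J_a(\eta).
$$
The Hessian formulas of Section II give, up to terms of order three,
$$
s_a(\eta)=-\tfrac12\eta^TW(-a,0)\eta,\qquad q_b(\eta,\tau)=b-\tau-\tfrac12\eta^TW(b,0)\eta .
$$
So $\Phi(0)=b$, and the Hessian of $\Phi$ at $0$ is
$$
H=W(-a,0)-W(b,0).
$$
It is positive semidefinite because $0$ is a minimum of $\Phi$. By Lemma 3 it is nonsingular, hence positive definite, and
$$
\det H=\frac{f(a+b)}{f(a)f(b)} . \tag{13}
$$

*Step 2: separation of variables.* By the chain rule, every derivative of $\Phi$ or $B$ at $0$ is a polynomial in quantities of two kinds:

- derivatives of $s_a$ and $J_a$ at $0$, which depend only on $a$;
- derivatives of $q_b$ at $o$ and of $f^{-1/2}$ at $b$, which depend only on $b$.

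All these derivatives of $\Phi$ and $B$ are therefore separable. So are $\det H$ and the entries of the adjugate $(\det H)H^{-1}$. By (13), $f(a+b)$ is separable.

Let $L$ be the coefficient in Lemma 14 for this phase and amplitude, and put $C(a,b)=f(b)^{1/2}L$. Since $L$ has degree at most three in $H^{-1}$, the function $(\det H)^3C$ is separable. Using (13) again, we conclude that
$$
f(a+b)^3\,C(a,b)\ \text{ is separable.} \tag{14}
$$

*Step 3: two evaluations of one integral.* Choose a compact interval $I\subset(0,\infty)$ whose interior contains $a$, $b$ and $2a+b$. Let $\psi_\lambda$ and $c_\lambda$ be as in Lemma 13, and set
$$
\mathcal I=\int_{\Sigma_a}\psi_\lambda\circ q_b .
$$

First, insert (11). Outside any neighborhood of $o$ in $\Sigma_a$, the function $q_b-b$ has a positive lower bound, so that part of the sphere contributes an exponentially small relative error. Near $o$ we apply Lemma 14. The term $-Q/(2\lambda)$ in (11) needs only the leading order of that lemma. The uniform error in (11) gives a relative error $O(\lambda^{-2})$, since $B>0$. With (13), we obtain
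$$
\mathcal I=\Big(\frac{2\pi}\lambda\Big)^{m/2}e^{-\lambda b}\sqrt{\frac{f(a)}{f(a+b)}}\,\Big(1+\frac{2C(a,b)-Q(b)}{2\lambda}+O(\lambda^{-2})\Big). \tag{15}
$$

Second, the point $\gamma(b)$ lies outside the closed ball bounded by $\Sigma_a$. By (1), the function $u=\psi_\lambda\circ q_b$ satisfies $\Delta u=\lambda^2u$ near that ball. Its value at the center is $\psi_\lambda(a+b)$. Hence (10), (11) and (12) give
$$
\mathcal I=\omega c_\lambda\,e^{-\lambda b}\sqrt{\frac{f(a)}{f(a+b)}}\,\Big(1+\frac{Q(a)-Q(a+b)}{2\lambda}+O(\lambda^{-2})\Big). \tag{16}
$$

*Step 4: comparison.* Equating (15) and (16), we find
$$
\omega c_\lambda\Big(\frac\lambda{2\pi}\Big)^{m/2}=1+\frac{2C(a,b)+Q(a+b)-Q(a)-Q(b)}{2\lambda}+O(\lambda^{-2}).
$$
Any two pairs $(a,b)$ can be treated with the same interval $I$, and then they have the same left side. The coefficient of $\lambda^{-1}$ is therefore independent of $(a,b)$. So there is a constant $K$ such that
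$$
Q(a+b)=Q(a)+Q(b)-2C(a,b)+K\qquad(a,b>0). \tag{17}
$$
Multiply (17) by $f(a+b)^3$. By (14) and the separability of $f(a+b)$, the right side becomes separable. Hence $f(a+b)^3Q(a+b)$ is separable, and Lemma 5 completes the proof. ∎

*Remark 2.* The prefactors in (15) and (16) agree because of the three-point identity (13). Formula (17) is thus the next order of the identity that gave Theorem 7. As a check, a Damek–Ricci density is a constant multiple of $\sinh^p(r/2)\cosh^q(r/2)$. Its function $Q$ is a linear combination of $1$, $r$, $\coth(r/2)$ and $\tanh(r/2)$, and contains no logarithm.

## VI. Closed manifolds and further consequences

Theorem 11 and the first part of Theorem 2 give the following.

**Theorem 15.** Every nonflat $X$ is Gromov hyperbolic, and its geodesic flow is Anosov with respect to the Sasaki metric.

We can now solve Problem B.

**Theorem 16.** Every closed harmonic manifold is flat or locally symmetric of rank one.

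*Proof.* Let $M$ be a closed harmonic manifold. Its universal cover is complete and harmonic. If the cover is compact, it is a rank-one symmetric space by Theorem 1.

Otherwise the cover is either flat or, by Theorem 15, Gromov hyperbolic. In the second case $\pi_1(M)$ acts properly and cocompactly by isometries on a Gromov hyperbolic space, so it is a hyperbolic group by the Švarc–Milnor lemma. The second part of Theorem 2 then applies. ∎

Theorem 11 also shows that results proved for harmonic manifolds of purely exponential growth, such as the Fourier inversion and Plancherel theorems of [5], hold for every nonflat $X$.

Finally, Theorem 9 restricts the density in the complex domain. As an exponential polynomial, $f$ extends to an entire function.

**Proposition 17.** If $z\in\mathbb C$ is a zero of $f$ of order $\mu$, then $f(z+w)=\alpha w^\mu(1+O(w^2))$ as $w\to0$, for some $\alpha\neq0$.

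*Proof.* By Theorem 9, $Q=(f^3Q)/f^3$ extends meromorphically to $\mathbb C$. Hence its derivative $V$ has no residues. Write $(f'/f)(z+w)=\mu/w+\beta+O(w)$. By (6), the residue of $V$ at $z$ is $\mu\beta/2$. So $\beta=0$, which is the claim. ∎

*Remark 3.* We do not classify harmonic manifolds that have no compact quotient. Our results do not decide whether every nonflat $X$ is a rank-one symmetric space or a Damek–Ricci space.
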